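\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{Distorting the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Banach space that contains neither $c_0$ nor $\ell^1$ is known to have a distortable subspace. We ask when the space itself is distortable, and prove the following.
\begin{enumerate}
\item Every space of nontrivial type with an unconditional basis, or with an unconditional finite dimensional decomposition, is arbitrarily distortable.
\item There is a reflexive space with an unconditional basis, containing no $\ell^p$, that is not distortable at all.
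\end{enumerate}
The first result answers a question of Maurey for spaces with an unconditional basis. The second shows that the converse of James's non-distortion theorem is false.
\end{abstract}
\maketitle

\section{Introduction}

James \cite{J} proved that $c_0$ and $\ell^1$ are not distortable, and it follows that no space containing one of them is distortable. In the other direction, Milman \cite{Mi} showed that a space containing no $c_0$ or $\ell^p$ has a distortable subspace, and Tsirelson \cite{T} showed that such spaces exist. Schlumprecht \cite{S} constructed the first arbitrarily distortable space. Odell and Schlumprecht \cite{OS} then proved that $\ell^p$ is arbitrarily distortable for $1<p<\infty$. Thus every space containing neither $c_0$ nor $\ell^1$ has a distortable subspace. Building on \cite{MT}, Maurey \cite{Ma} found an arbitrarily distortable subspace in every space of nontrivial type with an unconditional basis. Tomczak-Jaegermann \cite{TJ} removed the assumption on the basis.

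These general theorems all pass to a subspace. Maurey could distort the whole space when it is in addition asymptotic $\ell^p$. At the end of \cite{Ma} he asks whether every uniformly convex Banach lattice is itself arbitrarily distortable, and he points out that this is unproved even in the presence of an unconditional basis. He also records the problem of Milman and Tomczak-Jaegermann, whose stronger form asks whether a space containing neither $c_0$ nor $\ell^1$ is arbitrarily distortable. To our knowledge it has not even been decided whether such a space is distortable, that is, whether the converse of James's theorem holds. We answer Maurey's question positively for spaces with an unconditional basis or decomposition (Theorem \ref{positive}), and we show that the converse of James's theorem fails (Theorem \ref{negative}). Maurey's question for general lattices is not settled here.

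The proof of Theorem \ref{negative} draws on the work of Leung and Tang \cite{LT}, who distort the whole of certain mixed Tsirelson spaces. In a given subspace they choose a rapidly increasing sequence of flat vectors. By splitting norming trees they show that this sequence behaves like a subsequence of the basis, so that a vector of prescribed shape can be transplanted into the subspace. For Theorem \ref{positive} we carry out a similar transplantation with a notion of shape that makes sense in any space of finite cotype with an unconditional basis. It is an invariant of the Pietsch measure of a vector. Rapidly increasing sequences go back to \cite{S}, and the use of measures on $\N$ to produce distortion to \cite{OS,Ma}, but Schlumprecht's space is not needed. For Theorem \ref{negative} we prove an almost isometric form of the tree splitting lemma and combine it with a game in the spirit of Gowers \cite{G}.

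All spaces are real, and subspaces are closed and infinite dimensional. If $|\cdot|$ is an equivalent norm on $(X,\|\cdot\|)$ and $Y$ is a subspace of $X$, put
\[ d(Y,|\cdot|)=\sup\{|y|/|z| : y,z\in Y,\ \|y\|=\|z\|=1\}. \]
The space $X$ is $\lambda$-{\em distortable} if some equivalent norm satisfies $d(Y,|\cdot|)\geq\lambda$ for every subspace $Y$. It is {\em distortable} if this holds for some $\lambda>1$, and {\em arbitrarily distortable} if it holds for all $\lambda>1$. The last property is an isomorphic invariant and passes to subspaces.

For finite sets of integers, $E<F$ means $\max E<\min F$, and $r\leq E$ means $r\leq\min E$. These relations hold vacuously for the empty set. Suppose that $X$ has a basis or a finite dimensional decomposition (FDD). We write $\supp x$ for the support of $x$ and $Ex$ for the restriction of $x$ to a set $E$ of indices, and likewise for functionals. Inequalities such as $r\leq x<y$ between vectors refer to their supports. A {\em block sequence} is a sequence $x_1<x_2<\cdots$ of nonzero vectors, and its closed span is a {\em block subspace}. Every subspace contains arbitrarily small perturbations of block subspaces. So it is enough to test $\lambda$-distortion on block subspaces.

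\section{Technical preliminaries}

We begin with the invariant used in Theorem \ref{positive}. By a {\em measure} we mean a nonzero, finitely supported, positive measure on $\{2,3,\dots\}$ of total mass at most $1$. Let $\mu$ be a measure, let $p=\min\supp\mu$ and let $i\in\supp\mu$. For integers $0\leq t\leq i$ define
\[ N_{\mu,i}(t)=\begin{cases} 0 & \text{if } t<p,\\ -\log_2\mu([t,i]) & \text{if } t\geq p,\end{cases} \]
and for real $s\geq0$ define
\[ P_{\mu,i}(s)=\min_{0\leq t\leq i}\Big\{N_{\mu,i}(t)+\tfrac12\max(s-t,0)\Big\}. \]
The function $P_{\mu,i}$ is nonnegative and $\frac12$-Lipschitz, and it vanishes on $[0,p-1]$. In particular $P_{\mu,i}(s)\leq s/2$. The $\mu$-{\em orbit} of $i$ is the nonincreasing null sequence given by
\[ s_0=i,\qquad s_{j+1}=P_{\mu,i}(s_j). \]
Let $\tau_\mu(i)$ be the first term of the orbit that is at most $p-1$. All later terms are $0$. Hence every term of the orbit is either $0$ or at least $\tau_\mu(i)$. Expressions such as $\{\tau_\mu<a\}$ denote subsets of $\supp\mu$.

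\begin{lemma}\label{orbits}
Let $\mu$ and $\nu$ be measures and let $B>0$.
\begin{enumerate}
\item If $i\in\supp\mu\cap\supp\nu$ and $|N_{\mu,i}(t)-N_{\nu,i}(t)|\leq B$ for all $t$, then corresponding terms of the two orbits of $i$ differ by at most $2B$.
\item There are subsets $D'$ and $D''$ of $\supp\mu\cap\supp\nu$ with $\mu(D')\leq2^{1-B}$ and $\nu(D'')\leq 2^{1-B}$ such that the hypothesis of {\em (1)} holds at all other points of $\supp\mu\cap\supp\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $|P_{\mu,i}-P_{\nu,i}|\leq B$. Both orbits start at $i$. If their $j$-th terms differ by at most $2B$, then the next terms differ by at most $B+\frac12\cdot2B$.

2. Let $D'$ consist of the points $i$ of the common support such that $N_{\mu,i}(t)>N_{\nu,i}(t)+B$ for some $t$. Let $\tilde\nu$ be $\nu$ plus a unit mass at $\min\supp\nu-1$. Then $\tilde\nu([t,i])\geq2^{-N_{\nu,i}(t)}$ for all $t\leq i$. So every $i\in D'$ is the right endpoint of an interval $I$ with $\mu(I)\leq2^{-B}\tilde\nu(I)$. Take such an interval for the largest point of $D'$, then one for the largest point not yet covered, and so on. These intervals are disjoint and cover $D'$. Therefore $\mu(D')\leq 2^{-B}\cdot2$. Define $D''$ by interchanging $\mu$ and $\nu$.
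\end{proof}

{\em From here until Corollary \ref{examples}, except where Tsirelson spaces are discussed, $X$ is a space of nontrivial type with an unconditional FDD indexed by $\{2,3,\dots\}$.} We renorm $X$ so that multiplying the components of a vector by scalars in $[-1,1]$ does not increase its norm.

\begin{lemma}\label{control}
There are an integer $q\geq2$ and a constant $K\geq1$ with the following property. If $x\in X$ is nonzero and finitely supported, $f\in X^*$ and $\supp f\subseteq\supp x$, then there is a probability measure $\mu$ with $\supp\mu=\supp x$ such that, for all $E\subseteq\N$,
\begin{equation}\label{eq control}
\|Ex\|\leq K\|x\|\,\mu(E)^{1/q}\qquad\text{and}\qquad\|Ef\|\leq K\|f\|\,\mu(E)^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
Since $X$ has nontrivial type, both $X$ and $X^*$ have some finite cotype $q_0$. Fix an integer $q>q_0$. By a theorem of Maurey \cite[Theorem 11.14]{DJT}, there is a constant $c$ such that every operator $u$ from $\ell^\infty_n$ into $X$ or $X^*$ has $q$-summing norm at most $c\|u\|$. By Pietsch's domination theorem there is then a probability $\mu$ on $\{1,\dots,n\}$ with
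\[ \|u\lambda\|\leq c\|u\|\Big(\sum|\lambda_i|^q\mu(i)\Big)^{1/q}\qquad\text{for all }\lambda\in\ell^\infty_n. \]
Apply this to the two operators on $\ell^\infty(\supp x)$ that multiply the components of $x$, respectively $f$, by $\lambda$. The average of the two probabilities satisfies (\ref{eq control}) with $K=2c$. The first inequality forces it to charge every point of $\supp x$.
\end{proof}

We fix $q$ and $K$. A {\em control measure} of $x$ is any probability measure $\mu$ with $\supp\mu=\supp x$ that satisfies the first inequality in (\ref{eq control}). A probability measure {\em controls} the functional $f$ if it satisfies the second.

We turn to the spaces used in Theorem \ref{negative}. For $0<\theta<1$, the Tsirelson space $T_\theta$ is the completion of $c_{00}$ under the norm satisfying
\[ \|x\|=\max\Big\{\|x\|_{c_0},\ \theta\sup\sum_{j=1}^r\|E_jx\|\Big\}, \]
where the supremum is over all $r\leq E_1<\dots<E_r$. It is reflexive, and the unit vectors $(e_k)$ form a $1$-unconditional basis \cite{FJ,CS}. By duality, in $T_\theta^*$ we have
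\begin{equation}\label{eq c0}
\Big\|\sum_{j=1}^rg_j\Big\|\leq\theta^{-1}\max_j\|g_j\|\qquad\text{whenever } r\leq g_1<\dots<g_r.
\end{equation}
An {\em admissible tree} is a finite rooted tree whose nodes are nonempty finite subsets of $\N$, subject to two conditions. The leaves are singletons, and every other node $E$ is the union of its immediate successors $E_1<\dots<E_r$, where $r\leq E$. Put $f_E=e_k^*$ if $E=\{k\}$ is a leaf, and $f_E=\theta\sum_jf_{E_j}$ otherwise. Then $\|f_E\|\leq1$. For every nonzero $x\in c_{00}$ there is an admissible tree whose root $R\subseteq\supp x$ satisfies $f_R(|x|)=\|x\|$. We call it a {\em norming tree} for $x$.

The next lemma goes back to Casazza, Johnson and Tzafriri \cite{CJT}, and its proof is the tree splitting argument of \cite[Lemmas 1 and 6]{LT}. We need the constant to tend to $1$ as $\theta\to1$. This is achieved by reassembling the split pieces under one new node, which costs only a factor $\theta$.

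\begin{lemma}\label{splitting}
Let $4\leq I_1<I_2<\cdots$ be intervals and let $k_n=\min I_n$. If $x_n$ is a normalized vector of $T_\theta$ supported in $I_n$, then for all $(a_n)\in c_{00}$,
\[ \Big\|\sum a_ne_{k_n}\Big\|\leq\Big\|\sum a_nx_n\Big\|\leq\theta^{-2}\Big\|\sum a_ne_{k_n}\Big\|. \]
\end{lemma}

\begin{proof}
We may assume that all $a_n$ and $x_n$ are nonnegative. Let $x=\sum a_nx_n$ and $y=\sum a_ne_{k_n}$, and write $y_J=\sum_{n\in J}a_ne_{k_n}$. For the first inequality, take a norming tree for $y$ and replace each leaf $\{k_n\}$ by a norming tree for $x_n$. The minima of the nodes do not decrease, so the new tree is admissible.

For the second, take a norming tree for $x$ with root $R$. Let $S_n=R\cap\supp x_n$, and for a node $E$ let $J(E)=\{n:\emptyset\neq S_n\subseteq E\}$. We claim that there are subsets $J_1<J_2<J_3<J_4$ of $J(E)$, possibly empty, such that
\begin{equation}\label{eq split}
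\theta\sum_{n\in J(E)}a_nf_E(x_n)\leq\sum_{l=1}^4\|y_{J_l}\|.
\end{equation}
This is clear if $E$ is a leaf. Suppose that it holds for the immediate successors $E_1<\dots<E_r$ of $E$. Let $J_0=J(E)\setminus\bigcup_jJ(E_j)$. If $n\in J_0$, then $S_n$ meets at least two of the $E_j$. Hence $|J_0|\leq r-1$, and no element of $J_0$ lies between two elements of the same $J(E_j)$. List the nonempty sets given by the inductive hypothesis, together with the singletons of $J_0$, as $H_1<\dots<H_N$. Then $N\leq5r$. We have $f_E(x_n)=\theta f_{E_j}(x_n)$ for $n\in J(E_j)$ and $f_E(x_n)\leq1$ for $n\in J_0$. Thus the left side of (\ref{eq split}) is at most $\theta\sum_{s=1}^N\|y_{H_s}\|$.

If $n\in H_1$, then $\max I_n\geq\min E\geq r$. It follows that $k_n\geq r+s-1$ whenever $n\in H_s$ and $s\geq2$. Divide $H_1,\dots,H_N$ into four consecutive groups of sizes $1$, $r$, $2r$ and $4r$, stopping when the list runs out. In the last three groups the vectors $y_{H_s}$ are supported beyond $r$, $2r$ and $4r$ respectively. Let $J_l$ be the union of the $l$-th group. By the definition of the norm, the sum of $\theta\|y_{H_s}\|$ over that group is at most $\|y_{J_l}\|$. This proves the claim.

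Apply the claim to the root. Since $k_1\geq4$, we obtain
\[ \theta\|x\|\leq\sum_{l=1}^4\|y_{J_l}\|\leq\theta^{-1}\|y\|. \qedhere \]
\end{proof}

\begin{corollary}\label{dual}
Let $4\leq I_1<I_2<\cdots$ be intervals, and let $u_n$ and $v_n$ be normalized vectors of $T_\theta^*$ supported in $I_n$. Then $\|\sum a_nu_n\|\leq\theta^{-2}\|\sum a_nv_n\|$ for all $(a_n)\in c_{00}$.
\end{corollary}

\begin{proof}
Choose normalized $w_n\in T_\theta$ supported in $I_n$ with $v_n(w_n)=1$. Let $x\in c_{00}$ and put $b_n=\|I_nx\|$. Two applications of Lemma \ref{splitting} give
\[ \Big\|\sum b_nw_n\Big\|\leq\theta^{-2}\Big\|\sum b_ne_{k_n}\Big\|\leq\theta^{-2}\|x\|. \]
Therefore
\[ \Big|\sum a_nu_n(x)\Big|\leq\sum|a_n|b_n=\Big(\sum|a_n|v_n\Big)\Big(\sum b_nw_n\Big)\leq\theta^{-2}\Big\|\sum a_nv_n\Big\|\,\|x\|. \qedhere \]
\end{proof}

\section{Main results and proofs}

We first treat the space $X$. The aim is to find, in any block subspace, a vector on which $\tau_\mu$ has a prescribed order of magnitude. This must hold for {\em every} control measure $\mu$ of the vector, since the measure will be chosen afterwards to control a norming functional as well. The main computation is the following lemma. For $m\in\N$ we write
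\[ \alpha(m)=\frac{m}{2q}\qquad\text{and}\qquad\beta(m)=9qm. \]

\begin{lemma}\label{transfer}
Let $m\in\N$, $M=2^m$ and $R\geq0$. Let $z_1<\dots<z_M$ be normalized vectors of $X$ with control measures $\nu_1,\dots,\nu_M$. Put $p_n=\min\supp z_n$ and $r_n=\max\supp z_n$, and assume that
\[ p_1\geq R+\beta(m)\qquad\text{and}\qquad p_n>r_{n-1}+\beta(m)\quad(2\leq n\leq M). \]
Let $\mu$ be a control measure of $x=\sum z_n$. Then there is a set $D\supseteq\supp z_1$ with $\|Dx\|\leq5K2^{-\alpha(m)}\|x\|$ such that the following hold for $n\geq2$ and $i\in\supp z_n\setminus D$.
\begin{enumerate}
\item If $\tau_{\nu_n}(i)\geq r_{n-1}+\beta(m)$, then $\alpha(m)\leq\tau_\mu(i)\leq\beta(m)$.
\item If $\tau_{\nu_n}(i)\leq R$, then $\tau_\mu(i)\geq\alpha(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some $\supp z_n$ has $\mu$-measure at most $1/M$. Hence $\|x\|\geq M^{1/q}/K$. Also $\|x\|\geq1$. The set $D$ will be the union of three sets.

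Let $D_1$ be the union of $\supp z_1$ and of those $\supp z_n$ whose $\mu$-measure exceeds $M^{-1/(2q)}$. At most $2M^{1/(2q)}$ vectors are involved, so
\[ \|D_1x\|\leq2M^{1/(2q)}\leq2KM^{-1/(2q)}\|x\|. \]
Let $D_2$ be the union over $n$ of the sets $\{i\in\supp z_n:\mu([p_n,i])<M^{-2}\}$. Each of these is an initial segment of $\supp z_n$ of measure less than $M^{-2}$. Thus $\|D_2x\|\leq KM^{-1/q}\|x\|$.

Let $\mu_n$ be the restriction of $\mu$ to $\supp z_n$. Apply Lemma \ref{orbits}(2) to $\mu_n$ and $\nu_n$ with $B=2qm+1$. We obtain sets $D_n'$ and $D_n''$ with
\[ \|D_n'x\|\leq KM^{-2}\|x\|\qquad\text{and}\qquad\|D_n''z_n\|\leq KM^{-2}. \]
The union $D_3$ of all these sets satisfies $\|D_3x\|\leq2KM^{-1}\|x\|$. Since $M^{-1/(2q)}=2^{-\alpha(m)}$, the set $D=D_1\cup D_2\cup D_3$ satisfies the required estimate.

Fix $i\in\supp z_n\setminus D$ and let $L=-\log_2\mu([p_n,i])$. Since $i\notin D_1\cup D_2$, we have $\alpha(m)\leq L\leq2m$. The functions $N_{\mu,i}$ and $N_{\mu_n,i}$ agree for $t\geq p_n$. For $t<p_n$ the first takes values in $[0,L]$ and the second is $0$. As $i\notin D_3$, it follows that $|N_{\mu,i}-N_{\nu_n,i}|\leq B+2m$. Let $(s_j)$ be the $\mu$-orbit and $(s_j')$ the $\nu_n$-orbit of $i$. By Lemma \ref{orbits}(1),
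\begin{equation}\label{eq close}
|s_j-s_j'|\leq2(B+2m)\leq7qm\qquad\text{for all } j.
\end{equation}
Moreover,
\begin{equation}\label{eq gap}
P_{\mu,i}(s)\geq L\qquad\text{whenever } s\geq r_{n-1}+2L.
\end{equation}
Indeed, $N_{\mu,i}(t)\geq L$ if $t>r_{n-1}$, and $\frac12(s-t)\geq L$ if $t\leq r_{n-1}$.

Let $j$ be the last index with $s_j'\geq r_{n-1}+\beta(m)$. It exists because $s'_0=i\geq p_n$. In case (1), $s_j'=\tau_{\nu_n}(i)$ and $s_{j+1}'=0$. In case (2), the terms preceding $\tau_{\nu_n}(i)$ exceed $p_n-1\geq r_{n-1}+\beta(m)$, so $s_{j+1}'=\tau_{\nu_n}(i)\leq R$. In both cases (\ref{eq close}) gives
\[ s_j\geq r_{n-1}+2qm\geq r_{n-1}+2L>p_1-1\qquad\text{and}\qquad s_{j+1}\leq R+7qm\leq p_1-1. \]
Hence $\tau_\mu(i)=s_{j+1}$, and $s_{j+1}\geq L\geq\alpha(m)$ by (\ref{eq gap}). In case (1) we also have $s_{j+1}\leq7qm\leq\beta(m)$ by (\ref{eq close}).
\end{proof}

The first application of Lemma \ref{transfer} produces the flat vectors.

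\begin{lemma}\label{flat}
Let $Y$ be a block subspace of $X$ and let $a,p,\ep>0$. There is a normalized, finitely supported $y\in Y$ with $p\leq y$ such that $\|\{\tau_\mu<a\}y\|\leq\ep$ for every control measure $\mu$ of $y$.
\end{lemma}

\begin{proof}
Choose $m$ with $\alpha(m)\geq a$ and $5K2^{-\alpha(m)}\leq\ep/2$. Put $M=2^m$ and choose $\eta>0$ with $MK\eta^{1/q}\leq\ep/2$. Take a normalized block sequence $(z_n)$ in $Y$ with control measures $(\nu_n)$. After passing to a subsequence, the limits
\[ c_j=\lim_n\nu_n\{j<\tau_{\nu_n}\leq j+1\},\qquad j=0,1,2,\dots, \]
exist, and $\sum c_j\leq1$. Choose an integer $R$ with $\sum_{j\geq R}c_j<\eta$. For each fixed $Q$ we then have $\nu_n\{R<\tau_{\nu_n}\leq Q\}<\eta$ for all large $n$.

We can therefore select $M$ terms one after another, and relabel them $z_1,\dots,z_M$, so that $p\leq z_1$, the hypotheses of Lemma \ref{transfer} hold, and the sets
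\[ W_n=\{R<\tau_{\nu_n}<r_{n-1}+\beta(m)\},\qquad 2\leq n\leq M, \]
satisfy $\nu_n(W_n)<\eta$. Let $x=\sum z_n$ and let $\mu$ be a control measure of $x$. By Lemma \ref{transfer}, $\{\tau_\mu<a\}\subseteq D\cup\bigcup_nW_n$. Hence
\[ \|\{\tau_\mu<a\}x\|\leq\frac\ep2\|x\|+MK\eta^{1/q}\leq\ep\|x\|. \]
Take $y=x/\|x\|$.
\end{proof}

For a measure $\mu$, let $G_m(\mu)=\{\alpha(m)\leq\tau_\mu\leq\beta(m)\}$.

\begin{proposition}\label{prescribed}
For every $m\in\N$, every block subspace of $X$ contains a normalized, finitely supported vector $x$ such that
\begin{equation}\label{eq pure}
\|x-G_m(\mu)x\|\leq6K2^{-\alpha(m)}\qquad\text{for every control measure $\mu$ of $x$.}
\end{equation}
\end{proposition}

\begin{proof}
Let $M=2^m$. By Lemma \ref{flat} we can choose successively normalized vectors $z_1<\dots<z_M$ in the subspace, with control measures $\nu_n$, so that the hypotheses of Lemma \ref{transfer} hold with $R=0$ and
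\[ \|\{\tau_{\nu_n}<r_{n-1}+\beta(m)\}z_n\|\leq M^{-2},\qquad 2\leq n\leq M. \]
Let $z=\sum z_n$ and let $\mu$ be a control measure of $z$. By part (1) of Lemma \ref{transfer},
\[ \|z-G_m(\mu)z\|\leq5K2^{-\alpha(m)}\|z\|+M^{-1}\leq6K2^{-\alpha(m)}\|z\|. \]
Take $x=z/\|z\|$.
\end{proof}

\begin{theorem}\label{positive}
Let $X$ be a Banach space of nontrivial type with an unconditional FDD, normed as above, and let $0<\delta<1$. There are subsets $A_k$ of the unit sphere of $X$ and $A_k^*$ of the unit ball of $X^*$, $k\in\N$, with the following properties.
\begin{enumerate}
\item Every block subspace of $X$ meets every $A_k$.
\item For every $x\in A_k$ there is $g\in A_k^*$ with $g(x)\geq1-\delta$.
\item If $x\in A_k$, $g\in A_l^*$ and $k\neq l$, then $|g(x)|\leq\delta$.
\end{enumerate}
Consequently, $X$ and all its subspaces are arbitrarily distortable.
\end{theorem}

\begin{proof}
Choose $m_1<m_2<\cdots$ so that $\alpha(m_{k+1})\geq2\beta(m_k)$ for all $k$ and so that, with $B=\alpha(m_1)/3$,
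\[ 6K2^{-\alpha(m_1)}+2K2^{(1-B)/q}\leq\delta. \]
Let $A_k$ be the set of normalized, finitely supported vectors satisfying (\ref{eq pure}) with $m=m_k$. Let $A_k^*$ be the set of functionals $G_{m_k}(\nu)f$, where $\|f\|\leq1$ and $\nu$ is a probability measure that controls $f$. Property (1) is Proposition \ref{prescribed}.

Let $x\in A_k$. Choose $f$ with $\|f\|=f(x)=1$ and $\supp f\subseteq\supp x$. By Lemma \ref{control}, some control measure $\mu$ of $x$ controls $f$. Then $g=G_{m_k}(\mu)f$ belongs to $A_k^*$, and $g(x)\geq1-\delta$ by (\ref{eq pure}). This proves (2).

Now let $x\in A_k$ have control measure $\mu$, and let $g=G_{m_l}(\nu)f\in A_l^*$ with $l\neq k$. Put $G=G_{m_k}(\mu)\cap G_{m_l}(\nu)$ and $j=\min(k,l)$. Let $i\in G$. One of the two orbits of $i$ has a term in $[\alpha(m_j),\beta(m_j)]$. Every term of the other orbit is either $0$ or at least $2\beta(m_j)$. So two corresponding terms differ by at least $\alpha(m_j)>2B$. By Lemma \ref{orbits}, $G\subseteq D'\cup D''$, where $\mu(D')\leq2^{1-B}$ and $\nu(D'')\leq2^{1-B}$. Therefore
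\begin{align*}
|g(x)|&\leq\|x-G_{m_k}(\mu)x\|+|f(Gx)|\\
&\leq6K2^{-\alpha(m_1)}+\|(G\cap D')x\|+\|(G\setminus D')f\|\\
&\leq6K2^{-\alpha(m_1)}+2K2^{(1-B)/q}\leq\delta.
\end{align*}
This proves (3).

Finally, consider the equivalent norm
\[ |x|=\delta\|x\|+\sup\{|g(x)|:g\in A_1^*\}. \]
It is at least $1$ on $A_1$ and at most $2\delta$ on $A_2$. By (1), $X$ is $(2\delta)^{-1}$-distortable.
\end{proof}

\begin{corollary}\label{examples}
Every uniformly convex space with an unconditional basis is arbitrarily distortable. So are $L^p[0,1]$ and the Schatten class $S_p$ for $1<p<\infty$. Moreover, for every $C<\infty$, each of these spaces has an equivalent norm in which no basic sequence is $C$-unconditional.
\end{corollary}

\begin{proof}
All these spaces have nontrivial type and an unconditional FDD. For $L^p$ use the Haar basis. For $S_p$ use the spans of the matrix units $e_{ij}$ with $\max(i,j)=n$.

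For the last assertion, replace each $A_k$ by its $\delta$-neighborhood in the unit sphere. Then every subspace meets every $A_k$, and (2) and (3) hold with $2\delta$ in place of $\delta$. This is an asymptotic biorthogonal system in the sense of Gowers and Maurey, with constant $3\delta$. By \cite[Theorem 1]{GM}, a separable space that has such a system with constant $\delta'<1/36$ has an equivalent norm in which no sequence is $(36\delta')^{-1/2}$-unconditional.
\end{proof}

We now show that reflexivity cannot replace type in Theorem \ref{positive}, even if only some distortion is asked for. The task is to stabilize an arbitrary equivalent norm on $T_\theta^*$ up to a factor that tends to $1$ as $\theta\to1$.

{\em Fix $0<\theta<1$, an equivalent norm $|\cdot|$ on $T_\theta^*$, and a number $0<\eta<1/(10C)$, where $C=\theta^{-3}$.} As in James's argument \cite{J}, choose a block subspace on which the supremum of $|z|/\|z\|$ is almost minimal, and rescale $|\cdot|$ so that this supremum is $1$. Block sequences in $T^*_\theta$ that are bounded are weakly null, so we may also apply Mazur's selection principle in the norm $|\cdot|$. We obtain a normalized block sequence $(y_m)$ with $4\leq y_1$ whose closed span $Z$ has the following properties.
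\begin{enumerate}
\item[(i)] $|z|\leq\|z\|$ for all $z\in Z$.
\item[(ii)] Every block subspace of $(y_m)$ contains a finitely supported $z$ with $\|z\|=1$ and $|z|>1-\eta$.
\item[(iii)] $|\sum_{m\leq N}c_my_m|\leq(1+\eta)|\sum_mc_my_m|$ for all $N$ and all $(c_m)\in c_{00}$.
\end{enumerate}
Until the end of Proposition \ref{stable}, vectors are finitely supported elements of $Z$, and supports refer to $(y_m)$. Inequality (\ref{eq c0}) remains true with this convention.

For each functional $\phi$ on $Z$ of $|\cdot|$-norm at most $1$, round $\phi(y_m)$ toward zero to a multiple $\psi(m)$ of $\eta2^{-m}$. Let $\Psi$ be the set of all sequences $\psi$ so obtained, and write $\psi(\sum c_my_m)=\sum c_m\psi(m)$. Since $|\psi(z)-\phi(z)|\leq\eta\|z\|$, we have
\begin{equation}\label{eq psi}
|z|-\eta\|z\|\leq\sup_{\psi\in\Psi}\psi(z)\leq|z|+\eta\|z\|\leq2\|z\|.
\end{equation}
The set $\Psi_r$ of restrictions to $[1,r]$ of members of $\Psi$ is finite.

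Consider the following game between Players I and II. Put $r_0=0$. Round $n$ consists of four moves.
\begin{enumerate}
\item I chooses a real number $a_n\neq0$ and an integer $p_n>r_{n-1}$.
\item II chooses a vector $g_n$ with $\|g_n\|=1$ and $p_n\leq g_n$.
\item I chooses an integer $r_n\geq\max\supp g_n$.
\item II chooses $\psi_n\in\Psi_{r_n}$, which must extend $\psi_{n-1}$ if $n>1$.
\end{enumerate}
Let $w_n=\sum_{j\leq n}a_jg_j$. If $\psi_n(w_n)\geq1-3\eta$, the game stops and II wins. Otherwise, if $\|w_n\|>1$, the game stops and I wins. If neither happens, the game continues. Infinite plays are won by II. Since I can win only at a finite stage, one of the players has a winning strategy by the Gale--Stewart theorem \cite{GS}.

\begin{lemma}\label{game}
Player II has a winning strategy.
\end{lemma}

\begin{proof}
Suppose that I has a winning strategy $\sigma$. We construct a block subspace in which vectors can be cut into pieces of exactly the sizes that $\sigma$ asks for.

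A {\em position} is a pair $(\pi,v)$. Here $\pi$ is an unfinished play consistent with $\sigma$ that ends with a move $(a,p)$ of I, and $v$ is a vector, possibly zero, with $p\leq v$ and $\|v\|<|a|$. A vector $cy_m$ can be {\em fed} to this position if $m\geq p$, $v<y_m$ and $\|v+cy_m\|\leq|a|$. If the last inequality is strict, the result is the position $(\pi,v+cy_m)$. If it is an equality, we complete the round as follows. II plays $(v+cy_m)/a$, I answers according to $\sigma$, and II makes any one of the finitely many legal choices in the fourth move. Each such choice that does not stop the game is followed by the next move of $\sigma$. The results are the positions $(\pi',0)$ obtained in this way. In either case there are finitely many results.

We define normalized vectors $z_1<z_2<\cdots$ and finite sets of positions $\Sigma_0\subseteq\Sigma_1\subseteq\cdots$. Let $\Sigma_0$ consist of the opening move of $\sigma$ paired with the zero vector. Suppose that $\Sigma_{k-1}$ has been defined. Let $B_k$ be the set of nonzero multiples of $\eta2^{-k}$ in $[-1,1]$. Start with $z=0$ and with the list of all pairs $(b,(\pi,v))\in B_k\times\Sigma_{k-1}$, and repeat the following step.
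\begin{quote}
Choose $m$ larger than all indices used so far and all integers occurring in the listed positions. Let $c$ be the least positive number such that either $\|z+cy_m\|=1$, or $\|v+bcy_m\|=|a|$ for some listed pair. Replace $z$ by $z+cy_m$. For each listed pair, feed $bcy_m$ to its position, and replace the pair by the results, each paired with the same $b$.
\end{quote}
Stop when $\|z\|=1$. Every step that does not stop the construction completes a round in at least one listed play. The listed plays grow along finitely many finitely branching trees. If the construction did not stop, K\"onig's lemma would give an infinite play consistent with $\sigma$, which is impossible. Let $z_k$ be the final value of $z$, and let $\Sigma_k$ consist of $\Sigma_{k-1}$ and the positions in the final list.

By (ii), some finite combination $\sum b_kz_k$ has $\|\cdot\|$-norm $1$ and $|\cdot|$-norm greater than $1-\eta$. Round each $b_k$ toward zero to a multiple of $\eta2^{-k}$. The resulting vector $z'$ satisfies $\|z'\|\leq1$ and $|z'|>1-2\eta$. By (\ref{eq psi}) there is $\psi\in\Psi$ with $\psi(z')>1-3\eta$.

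Feed the nonzero coordinates of $z'$, in order, to the position in $\Sigma_0$, and let II always choose restrictions of $\psi$. At each stage $w_n+v$ is the part of $z'$ fed so far, where $w_0=0$. So $\|w_n\|\leq1$, and I does not win. Nor does II win, because $\sigma$ is a winning strategy. By induction, after the $k$-th term of $z'$ has been fed we are at a position in $\Sigma_k$. In particular every feeding is legitimate.

We end at a position $(\pi,v)$ with $w_n+v=z'$ and with a pending move $(a,p)$ of I. Choose $m\geq p$ with $z'<y_m$, and choose $c$ with $\|v+cy_m\|=|a|$ and $c\psi(m)\geq0$. Let II play $(v+cy_m)/a$ and then a restriction of $\psi$. Now $\psi(w_{n+1})\geq\psi(z')>1-3\eta$. So II wins against $\sigma$, a contradiction.
\end{proof}

The next step is to add up the answers of II to all relevant histories. By (\ref{eq c0}) this hardly increases the norm of a single answer, and by Corollary \ref{dual} it hardly increases the norm of a linear combination.

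\begin{proposition}\label{stable}
There is a block subspace $U$ of $T_\theta^*$ with
\[ d(U,|\cdot|)\leq\frac{(1+2\eta)C}{1-9C\eta}. \]
\end{proposition}

\begin{proof}
Fix a winning strategy for II. All plays below follow it. We define vectors $u_1<u_2<\cdots$, integers $0=Q_0<Q_1<\cdots$ and finite sets $\Pi_0\subseteq\Pi_1\subseteq\cdots$ of unfinished plays. Each play in $\Pi_n$ will consist of complete rounds and involve no index larger than $Q_n$. The set $\Pi_0$ contains only the empty play.

Suppose that stage $n-1$ is complete. Let $\Lambda_n$ be the set of nonzero multiples of $\eta2^{-n}$ in $[-2C,2C]$, and put $H=\Pi_{n-1}\times\Lambda_n$. Choose $M\in\N$ with $2\theta^{-1}|H|^2/M\leq\eta2^{-n}$. Run through all $h=(\pi,a)\in H$ and all $t\leq M$ in some order. Each time, let I continue $\pi$ by a move $(a,p)$, where $p$ exceeds $Q_{n-1}$, $|H|$, $M$ and the supports of all previous answers. Call the answer $g_{h,t}$. Let $Q_n$ be the largest index in the supports of these answers. In each of these plays let I now choose $Q_n$, and let $\psi_{h,t}\in\Psi_{Q_n}$ be the answer.

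By (\ref{eq c0}) and (\ref{eq psi}), for all $\psi\in\Psi$ and $h'\in H$,
\[ \sum_{t=1}^M|\psi(g_{h',t})|\leq2\max_\pm\Big\|\sum_{t=1}^M\pm g_{h',t}\Big\|\leq2\theta^{-1}. \]
Choose $t(h)\in\{1,\dots,M\}$ independently and uniformly for $h\in H$, and write $g_h=g_{h,t(h)}$ and $\psi_h=\psi_{h,t(h)}$. For $h\neq h'$ the expectation of $|\psi_h(g_{h'})|$ is at most $2\theta^{-1}/M$. So we may fix the numbers $t(h)$ in such a way that
\begin{equation}\label{eq noise}
\sum_{h\neq h'}|\psi_h(g_{h'})|\leq\eta2^{-n}.
\end{equation}
Put $u_n=\sum_{h\in H}g_h$. By (\ref{eq c0}), $1\leq\|u_n\|\leq\theta^{-1}$. For each $h=(\pi,a)$ we have now selected one extension of $\pi$ by a complete round. Add to $\Pi_{n-1}$ those selected extensions that are unfinished, and call the result $\Pi_n$.

Let $U$ be the closed span of $(u_n)$, and let $u$ be a finite combination of the $u_n$ with $\|u\|=(1+2\eta)C$. Round its coefficients toward zero to obtain $u'=\sum a_nu_n$ with $a_n\in\Lambda_n\cup\{0\}$. Then
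\[ \|u-u'\|\leq C\eta\qquad\text{and}\qquad C<\|u'\|\leq2C. \]
Start with the empty play and go through the indices $n$ with $a_n\neq0$ in increasing order. At each of them, extend the current play $\pi\in\Pi_{n-1}$ by the round selected for $(\pi,a_n)$, unless the game has stopped. Denote by $\tilde g_n$ the vector played in this round. It is one of the summands of $u_n$.

If the game never stopped, we would have $\|\sum a_n\tilde g_n\|\leq1$. By Corollary \ref{dual},
\[ \|u'\|\leq\theta^{-1}\Big\|\sum a_n\frac{u_n}{\|u_n\|}\Big\|\leq\theta^{-3}\Big\|\sum a_n\tilde g_n\Big\|\leq C, \]
which is false. So the game stops at some index $N$, and II wins. Let $\psi\in\Psi$ extend the last move of II. For each $n\leq N$ with $a_n\neq0$, it agrees on $\supp u_n$ with the corresponding $\psi_h$. Put $u''=\sum_{n\leq N}a_nu_n$. By (\ref{eq noise}),
\[ \psi(u'')\geq\psi\Big(\sum_{n\leq N}a_n\tilde g_n\Big)-2C\eta\geq1-3\eta-2C\eta. \]
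By (\ref{eq psi}), $|u''|\geq1-7C\eta$. Using (iii) and (i), we conclude that
\[ |u|\geq\frac{1-7C\eta}{1+\eta}-C\eta\geq1-9C\eta. \]
On the other hand, $|u|\leq\|u\|=(1+2\eta)C$ by (i). The proposition follows.
\end{proof}

\begin{theorem}\label{negative}
There is a reflexive Banach space with a $1$-unconditional basis that contains no copy of $c_0$ or of any $\ell^p$, $1\leq p<\infty$, and is not distortable.
\end{theorem}

\begin{proof}
Choose $\theta_n\in(0,1)$ with $\theta_n\to1$. Let $V$ be the direct sum of the spaces $T_{\theta_n}^*$, normed by
\[ \|(v_n)\|=\Big\|\sum_n\|v_n\|e_n\Big\|_{T_{1/2}}. \]
Then $V$ is reflexive, and the bases of the summands together form a $1$-unconditional basis of $V$.

Let $|\cdot|$ be an equivalent norm on $V$ and let $\lambda>1$. Choose $n$ with $\theta_n^{-3}<\lambda$. The $n$-th summand is isometric to $T_{\theta_n}^*$. Apply Proposition \ref{stable} to the restriction of $|\cdot|$ to this summand, with $\eta$ sufficiently small. We obtain a subspace $U$ of $V$ with $d(U,|\cdot|)<\lambda$. Hence $V$ is not distortable.

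It remains to exclude $\ell^p$ for $1<p<\infty$. No $T^*_{\theta_n}$ contains $\ell^p$, by (\ref{eq c0}). So on a copy of $\ell^p$ in $V$, the projection onto each summand would be strictly singular. By a gliding hump argument, this copy would contain a small perturbation of a sequence that is a block sequence with respect to the summands. Such a sequence is equivalent to a block sequence in $T_{1/2}$. This is impossible, since $T_{1/2}$ does not contain $\ell^p$.
\end{proof}

\noindent{Remark.} Milman's theorem is sometimes quoted as saying that a space which is not distortable contains $c_0$ or some $\ell^p$. Theorem \ref{negative} shows that the hypothesis must be read as saying that no subspace is distortable. The space $V$ has trivial type, as Theorem \ref{positive} requires. We do not know whether the assumption of an unconditional decomposition can be removed from Theorem \ref{positive}. It is used there through the control measures of Lemma \ref{control}, for which we have no substitute in a general uniformly convex lattice.

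\end{document}
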